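\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Sharp rank bounds for fixed subgroups of families]{Sharp rank bounds for the group fixed by a family of endomorphisms, and a counterexample to the Martino--Ventura conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be the subgroup fixed by a family of endomorphisms, not all surjective, of a surface group of rank $n$. Wu and Zhang proved that $\rk H\le n/2$. We prove that $\rk H\le\lfloor n/2\rfloor-D(m)$, where $m$ is the least number of endomorphisms needed to define $H$, and $D(1)=0$, $D(2)=2$, $D(m)=2^m-1$ for $m\ge3$. Equality is attained for every $m$ and all large $n$. The same term can be subtracted in the inertia inequality of Antol\'in and Jaikin-Zapirain, for both free and surface groups. The extremal examples disprove, in every rank at least $5$, the conjecture of Martino and Ventura that the subgroup fixed by a family of automorphisms (or endomorphisms) of a free group is the fixed subgroup of a single one.
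\end{abstract}
\maketitle

\section{Introduction}

A \emph{surface group} is the fundamental group of a closed surface, orientable or not, of negative Euler characteristic. Throughout, $G$ is a surface group or a nonabelian free group, of finite rank $n$. For a family $\mathcal B$ of endomorphisms of $G$, put $\Fix\mathcal B=\bigcap_{\phi\in\mathcal B}\Fix\phi$. ``Fixing'' a subgroup always means fixing it pointwise.

\subsection*{Known results}
For free groups, the bound $\rk\Fix\mathcal B\le n$ is due to Bestvina and Handel \cite{BH} for one automorphism, to Dicks and Ventura \cite{DV} for injective families, and to Bergman \cite{B} in general. For surface groups, Wu and Zhang \cite{WZ} extended the bounds of \cite{JWZ} from one endomorphism to families. They proved that $\rk\Fix\mathcal B\le n$, and that
\begin{equation}\label{WZ}
\rk\Fix\mathcal B\le n/2\quad\text{if $\mathcal B$ contains a non-surjective endomorphism.}
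\end{equation}
Zhang, Ventura and Wu \cite{ZVW} then showed that $\Fix\mathcal B$ lies in no subgroup of smaller rank. Finally, Antol\'in and Jaikin-Zapirain \cite{AJ} proved the Dicks--Ventura inertia conjecture for free and surface groups:
\begin{equation}\label{inert}
\rk(K\cap\Fix\mathcal B)\le\rk K\quad\text{for every finitely generated }K\le G.
\end{equation}
See \cite{J} for further work on inertia in free groups.

These results say that a family obeys the same bounds as a single endomorphism. Martino and Ventura \cite{MV} conjectured that, in a free group, the fixed subgroup of a family of automorphisms (respectively endomorphisms) actually is the fixed subgroup of a single one; see also \cite[Problem 3]{V}. They proved this for fixed subgroups of rank $n$, and showed that a subfamily of size at most $2n$ always suffices. The conjecture is known for $n=2$, and for automorphisms when $n=3$ \cite{M}.

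\subsection*{New results}
We show that families do define more subgroups than single endomorphisms, and we determine exactly how much \eqref{WZ} and \eqref{inert} improve for them.

Let $H=\Fix\mathcal B$ and let $K\le G$ be finitely generated. Let $m_K(H)$ be the least $m\ge1$ for which there are endomorphisms $\phi_1,\dots,\phi_m$ of $G$, fixing $H$ but not necessarily in $\mathcal B$, such that
\[K\cap\Fix\{\phi_1,\dots,\phi_m\}=K\cap H.\]
Thus $m(H):=m_G(H)$ is the least size of a nonempty family whose fixed subgroup is $H$. Put
\[D(1)=0,\qquad D(2)=2,\qquad D(m)=2^m-1\quad(m\ge3).\]

\begin{main}\label{A}
Let $\mathcal B$ be any family of endomorphisms of $G$, and let $H=\Fix\mathcal B$.
\begin{enumerate}
\item For every finitely generated $K\le G$, the number $m_K(H)$ is finite and
\[\rk(K\cap H)\le\rk K-D(m_K(H)).\]
\item If $G$ is a surface group and $\mathcal B$ contains a non-surjective endomorphism, then
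\[\rk H\le\lfloor n/2\rfloor-D(m(H)).\]
More generally, $\rk(K\cap H)\le\lfloor\frac12\rk K\rfloor-D(m_K(H))$ for every $K$ of finite index.
\item If $G$ is a surface group and $\mathcal B$ consists of epimorphisms, then $m(H)=1$. If moreover $H\neq1$, then $H$ is the fixed subgroup of one automorphism.
\end{enumerate}
\end{main}

When $m=1$ the inequalities are the known ones, and retractions show that they are sharp. For every $m\ge2$ they are strictly stronger, and again sharp.

\begin{main}\label{B}
Suppose that $m=2$ and $r\ge5$, or that $m\ge3$ and $r\ge2^{m+1}$.
\begin{enumerate}
\item The free group of rank $r$ has $m$ automorphisms whose common fixed subgroup $H$ satisfies $m(H)=m$ and $\rk H=r-D(m)$.
\item Every surface group with $\lfloor n/2\rfloor=r$ has $m$ non-surjective endomorphisms whose common fixed subgroup $H$ satisfies $m(H)=m$ and $\rk H=r-D(m)$.
\end{enumerate}
\end{main}

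\begin{maincor}
Let $r\ge5$. Both versions of the Martino--Ventura conjecture fail in the free group of rank $r$. In that group, and in every surface group with $\lfloor n/2\rfloor=r$, the maximum of $m(H)$ over all fixed subgroups satisfies
\[\lfloor\log_2r\rfloor-1\le\max_H m(H)\le\lfloor\log_2(r-1)\rfloor.\]
\end{maincor}

The first assertion and the lower bound follow from Theorem \ref{B}. For the upper bound, a fixed subgroup with $m(H)\ge3$ is noncyclic (see Section \ref{proofA}), so $2\le r-(2^{m(H)}-1)$ by Theorem \ref{A}. We do not decide the conjecture in rank $4$.

The proof of Theorem \ref{A} uses \eqref{inert}. It passes from endomorphisms to automorphisms of a free retract, then by Dehn twists to a finite group of automorphisms, and ends with a counting argument. The counterexample in rank $5$ (Section \ref{two}) uses only cancellation in free groups.

\section{Results used}

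In $G$, centralizers of nontrivial elements are maximal cyclic and roots are unique. The group $G$ is Hopfian. In a free group, no nontrivial element is conjugate to its inverse, free factors are malnormal, and a free factor meets any subgroup $L$ in a free factor of $L$. We write $\Aut(G/H)$ for the group of automorphisms fixing $H$. Besides \eqref{inert}, we use the following results, in which $F$ is a finitely generated free group.

\begin{itemize}
\item[(F1)] The image of a non-surjective endomorphism of a surface group is free of rank at most $\lfloor n/2\rfloor$. A surface group maps onto a free group of rank $\lfloor n/2\rfloor$, and so has a free retract of that rank. (Zieschang; see \cite[Lemma 2.7 and its proof]{WZ}.)

\item[(F2)] If $\phi$ is an endomorphism of $F$, then the \emph{stable image} $\bigcap_k\phi^k(F)$ is a retract of $F$, and $\phi$ restricts to an automorphism of it \cite{IT,Tu}.

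\item[(F3)] If $R,R'$ are free retracts of $G$ and $R\cap R'$ is noncyclic, then $R\cap R'$ is a retract of $R$. (See \cite[Lemma 18]{B} for free groups and \cite[Lemma 4.5]{WZ} for surface groups.)

\item[(F4)] Let $J\le F$ be finitely generated. As $L$ ranges over the finitely generated subgroups containing $J$, the smallest free factor of $L$ containing $J$ takes only finitely many values \cite{Ta}.

\item[(F5)] Every finite subgroup of $\Aut(F)$ is induced by a basepoint-preserving action on a finite connected graph with fundamental group $F$ \cite{C}. Its fixed subgroup is a free factor of $F$ \cite{DS}.

\item[(F6)] Let $H\le G$ be finitely generated, noncyclic, and contained in no proper free factor. Put $\Gamma=\Aut(G/H)$. The canonical cyclic JSJ tree $T_0$ of $G$ relative to $H$, which may be a point, has the following properties (\cite[Theorem 9.18]{GL17}, \cite[\S3.3 and \S4]{GL15}).

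The action of $G$ extends to $G\rtimes\Gamma$. There are finitely many $G$-orbits of edges, and edge stabilizers in $G$ are infinite cyclic. Each edge joins an \emph{ordinary} vertex, with noncyclic stabilizer, to a \emph{cyclic} vertex $w$, whose stabilizer $Z_w$ is a maximal cyclic subgroup. Distinct cyclic vertices have distinct stabilizers. The group $H$ fixes a unique vertex $v_0$. This vertex is rigid, and $\Gamma$ has finite image in $\mathrm{Out}(G_{v_0})$.
\end{itemize}

Since $H$ has trivial centralizer, the group $\Gamma$ in (F6) also has finite image in $\Aut(G_{v_0})$.

\section{Reduction to a minimal retract}

Call $R\le G$ a \emph{minimal retract over $H$} if $R$ is a free retract of $G$ containing $H$, and no proper retract of $R$ contains $H$. The use of retracts here follows \cite{B,WZ}.

\begin{lem}\label{retract}
Let $H\le G$ be noncyclic.
\begin{enumerate}
\item If $G$ is free, or if some non-surjective endomorphism fixes $H$, then there is a minimal retract over $H$.
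\item If $R$ is a minimal retract over $H$, then every endomorphism of $G$ fixing $H$ restricts to an automorphism of $R$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A proper retract of a finitely generated free group has smaller rank. So it suffices to find one free retract containing $H$. If $G$ is free, take $G$. Otherwise let $\beta$ be a non-surjective endomorphism fixing $H$. By (F1), $\beta(G)$ is free. The stable image $R_0$ of $\beta|_{\beta(G)}$ contains $H$, and (F2) gives a retraction $\pi:\beta(G)\to R_0$. Then $(\beta|_{R_0})^{-1}\pi\beta$ retracts $G$ onto $R_0$.

(2) Let $\rho:G\to R$ be a retraction and let $\phi$ fix $H$. The stable image of $\alpha=\rho\phi|_R$ is a retract of $R$ containing $H$, so it is $R$. Thus $\alpha\in\Aut(R)$. It follows that $R'=\phi(R)$ is mapped isomorphically onto $R$ by $\rho$, and that $\phi\alpha^{-1}\rho$ retracts $G$ onto $R'$. Since $H\le R\cap R'$, (F3) and minimality give $R\le R'$. As $\rho$ is injective on $R'$ and $\rho(R)=R$, we get $R'=R$. Hence $\phi|_R=\alpha$.
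\end{proof}

\section{Reduction to a finite group}

Relative JSJ trees are applied to fixed subgroups in \cite[\S8]{GL15}, and the group $P$ below is modelled on the algebraic closure studied in \cite{OV}. Part (3) is what allows us to obtain the exact function $D$.

\begin{prop}\label{twist}
Let $H$ and $\Gamma$ be as in {\rm(F6)}. There are a $\Gamma$-invariant subgroup $P\ge H$ and an element $\theta\in\Gamma$ such that:
\begin{enumerate}
\item the image of $\Gamma$ in $\Aut(P)$ is finite;
\item $\Fix\theta^k=P$ for every $k\ne0$;
\item for all $\gamma_1,\gamma_2\in\Gamma$ there are integers $j,k$ with
$\Fix(\gamma_1\theta^j)\cap\Fix(\gamma_2\theta^k)\le P$.
\end{enumerate}
\end{prop}

\begin{proof}
If $T_0$ is a point, take $P=G$ and $\theta=\mathrm{id}$. Assume that it is not.

\emph{Step 1: the tree.} For each cyclic vertex $w$, each edge $e$ at $w$ and each $z\in Z_w$, fold $e$ with $ze$. The quotient is a tree $T$, and $G\rtimes\Gamma$ acts on it because the construction is canonical. In the graph of groups, this replaces each edge group by the adjacent group $Z_w$, and amalgamates $Z_w$ to the adjacent ordinary vertex group along the old edge group. The cyclic vertices and their stabilizers are unchanged. Every edge at a cyclic vertex $w$ now has stabilizer $Z_w$.

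Let $v$ be the image of $v_0$, and put $P=G_v$. Then $\Gamma$ fixes $v$ and preserves $P$. The group $P$ is generated by $G_{v_0}$ and roots of elements of $G_{v_0}$. Roots are unique, so an automorphism fixing $G_{v_0}$ fixes $P$. This proves (1).

\emph{Step 2: the twist.} Distinct edges at a cyclic vertex $w$ lie in distinct $G$-orbits, since $Z_w$ fixes them all. We can therefore choose elements $z_e\in G_e$ with $z_{ge}=gz_eg^{-1}$, such that $z_e\ne z_{e'}$ whenever $e\ne e'$ share a cyclic vertex. For an oriented edge $e$, put $\lambda(e)=z_e$ if $e$ points to its cyclic vertex, and $\lambda(e)=z_e^{-1}$ otherwise. If $e_1\cdots e_l$ is the path from $x$ to $x'$, put
\[c_k(x,x')=\lambda(e_1)^k\cdots\lambda(e_l)^k,\qquad\text{and define}\qquad\theta_k(g)=c_k(v,gv)\,g.\]
We have $c_k(x,x')c_k(x',x'')=c_k(x,x'')$ and $c_k(gx,gx')=gc_k(x,x')g^{-1}$. Hence $\theta_k$ is an endomorphism, and it acts on each vertex stabilizer $G_u$ as conjugation by $c_k(v,u)$.

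Induction on the distance from $v$ to $u$ gives $\theta_k(c_l(v,u))=c_{k+l}(v,u)c_k(v,u)^{-1}$. Thus $\theta_k\theta_l=\theta_{k+l}$. So $\theta=\theta_1$ is an automorphism and $\theta^k=\theta_k$. It fixes $P$, so it lies in $\Gamma$.

\emph{Step 3: fixed elements outside $P$.} For $g\notin P$, let $w(g)$ be the vertex following $v$ on the segment $[v,gv]$. It is a cyclic vertex, and $Z_{w(g)}\le P$.

Suppose that $\delta\in\Gamma$ and that $\alpha=\delta\theta^k$ fixes some $g\notin P$. Then $\alpha$ fixes the segment $[v,gv]$. Let $v,w,u$ be its first three vertices, and write $Z_w=\langle z\rangle$. Since $\theta$ fixes $P$, we have $\delta(z)=\alpha(z)=z^{\pm1}$.

There is $y\in G_u\setminus Z_w$ with $\alpha(y)=y^{\pm1}$. Indeed, if $u=gv$, take $y\in gHg^{-1}\setminus Z_w$. Otherwise take a generator of the stabilizer of the next cyclic vertex on the segment. By the choice of the $z_e$, we have $c_k(v,u)=z^{Nk}$ for some $N\ne0$. Consequently,
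\begin{equation}\label{key}
\text{if }\delta(z)=z,\quad\text{then}\quad z^{Nk}\delta(y)z^{-Nk}=y^{\pm1}.
\end{equation}
For $\delta=\mathrm{id}$ and $k\ne0$, this makes $y$ commute with $z^{2Nk}$, which is impossible. This proves (2).

\emph{Step 4: for each $\delta\in\Gamma$ there is $k_0$ such that, whenever $|k|>k_0$ and $g\in\Fix(\delta\theta^k)\setminus P$, the automorphism $\delta$ inverts $Z_{w(g)}$.}

Let $\mathcal W$ be the set of neighbours $w$ of $v$ such that $\delta$ fixes $Z_w$. For $w\in\mathcal W$ with $Z_w=\langle z\rangle$, let $I(w)$ be the set of numbers $|i|$ such that $z^i\delta(y)z^{-i}=y^{\pm1}$ for some $y\in G\setminus Z_w$. By \eqref{key}, it suffices to show that $\bigcup_{w\in\mathcal W}I(w)$ is finite.

First, each $I(w)$ is finite. The group $\langle z\rangle$ acts properly discontinuously and cocompactly on $\Omega=\partial G\setminus\{z^{\pm\infty}\}$. Choose a compact set $\Delta\subset\Omega$ whose translates cover $\Omega$. The homeomorphism $\partial\delta$ preserves $\Omega$ and commutes with $z$. If $y$ is a solution for $i$, then $z^{2i}(\partial\delta)^2$ fixes $y^{+\infty}\in\Omega$, and so it fixes a point of $\Delta$. Thus $z^{2i}(\partial\delta)^2(\Delta)$ meets $\Delta$. This happens for only finitely many $i$.

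Next, suppose that $w$ and $pw$ both lie in $\mathcal W$, where $p\in P$. Then $p^{-1}\delta(p)$ centralizes $z$, say $\delta(p)=pz^i$. So $\delta^l(p)=pz^{il}$ for all $l\geq1$, and (1) forces $i=0$. Thus $\delta$ fixes $p$, and conjugation by $p$ shows that $I(pw)=I(w)$. The neighbours of $v$ fall into finitely many $P$-orbits, so Step 4 follows.

\emph{Step 5: proof of {\rm(3)}.} Choose $j,k$ with $|j|$, $|k|$ and $|k-j|$ larger than the constants of Step 4 for $\gamma_1$, $\gamma_2$ and $\gamma_1^{-1}\gamma_2$. Suppose that $g\notin P$ is fixed by both $\gamma_1\theta^j$ and $\gamma_2\theta^k$. Then $g'=\theta^j(g)\notin P$ is fixed by $\gamma_1^{-1}\gamma_2\theta^{k-j}$.

The automorphism $\theta$ fixes each neighbour of $v$, because it fixes its stabilizer. Hence $w(g')=w(g)$. By Step 4, all three of $\gamma_1$, $\gamma_2$ and $\gamma_1^{-1}\gamma_2$ invert the infinite cyclic group $Z_{w(g)}$. This is a contradiction.
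\end{proof}

\section{Finite groups of automorphisms}

\begin{lem}\label{finite}
Let $P$ be a finitely generated free group, $Q\le\Aut(P)$ a finite group, and $L\le P$ a finitely generated subgroup. Let $m\ge1$, and suppose that
\[d:=\rk L-\rk(L\cap\Fix Q)\le2^{m+1}-2.\]
Then there are $q_1,\dots,q_m\in Q$ with $L\cap\Fix\{q_1,\dots,q_m\}=L\cap\Fix Q$.
\end{lem}

\begin{proof}
Realize $Q$ on a based graph $X$ by (F5). Let $Y\to X$ be an immersion of a finite connected based graph with $\pi_1Y=L$. For an edge $e$ of $Y$, let $Q_e$ be the pointwise stabilizer of its image in $X$. An element $q$ fixes the class of a reduced based loop in $Y$ if and only if $q\in Q_e$ for every edge $e$ of the loop.

Call $e$ \emph{movable} if $Q_e\ne Q$. For a set $E$ of movable edges, let $Y_E$ be the component of the basepoint in the graph $Y\setminus E$ obtained by deleting these open edges. Then $\pi_1Y_E\ge L\cap\Fix Q$, with equality if $E$ contains all movable edges. Choose $E$ minimal such that equality holds.

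We claim that $|E|\le d$. By minimality, restoring any one edge $e\in E$ enlarges the fundamental group of the base component. So $e$ has one endpoint in $Y_E$, and its other endpoint lies either in $Y_E$ or in a component of $Y\setminus E$ that is not a tree. Now restore all the edges of $E$, one at a time. Each one either has both endpoints in the current base component, or attaches to it a component that is not a tree. Each step therefore raises the rank, which proves the claim.

It now suffices to find $q_1,\dots,q_m$ such that no $Q_e$ with $e\in E$ contains them all, since then every reduced based loop fixed by them lies in $Y_E$.

Consider any list of $l\ge1$ proper subgroups of $Q$. On average, an element of $Q$ lies in at most $l/2$ of them, while the identity lies in all of them. So some element lies in strictly fewer than $l/2$. In particular, if $l\le2^{i+1}-2$, some element lies in at most $2^i-2$ of them. Start with the list $(Q_e)_{e\in E}$, choose such an element, keep only the subgroups containing it, and repeat. After at most $m$ choices the list is empty.
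\end{proof}

\section{Proof of Theorem \ref{A}}\label{proofA}

\begin{prop}\label{free}
Let $R$ be a finitely generated free group, and let $H\le R$ be noncyclic and contained in no proper free factor. Put $\Gamma=\Aut(R/H)$ and assume that $H=\Fix\Gamma$. Let $K\le R$ be finitely generated, let $m\ge1$, and suppose that
\[\rk K-\rk(K\cap H)<D(m+1).\]
Then there are $\gamma_1,\dots,\gamma_m\in\Gamma$ with $K\cap\Fix\{\gamma_1,\dots,\gamma_m\}=K\cap H$.
\end{prop}

\begin{proof}
By \eqref{inert}, $H$ is finitely generated. Take $P$ and $\theta$ from Proposition \ref{twist}, and let $Q$ be the image of $\Gamma$ in $\Aut(P)$. Then $\Fix Q=H$. Put $J=K\cap H$ and $L=K\cap P$.

Since $P=\Fix\theta$, inequality \eqref{inert} shows that $P$ is finitely generated and that $\rk L\le\rk K$. Thus $\rk L-\rk J\le2^{m+1}-2$. By Lemma \ref{finite}, there are $\gamma_1,\dots,\gamma_m\in\Gamma$ with
\begin{equation}\label{inP}
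K\cap P\cap\Fix\{\gamma_1,\dots,\gamma_m\}=J.
\end{equation}
This remains true if we multiply the $\gamma_i$ by powers of $\theta$. If $m\ge2$, Proposition \ref{twist}(3) lets us arrange that $\Fix\{\gamma_1,\gamma_2\}\le P$, and we are done.

Let $m=1$, so that $\rk J\ge\rk K-1$. If $L=J$, use $\theta$. Assume that $L\ne J$. We begin with a pigeonhole argument in the manner of \cite{MV}. Put $L_k=K\cap\Fix(\gamma_1\theta^k)$. For $k\ne l$, the group $L_k\cap L_l$ lies in $\Fix\theta^{k-l}=P$, so it equals $J$ by \eqref{inP}. By (F4), there are $k\ne l$ such that $L_k$ and $L_l$ have the same smallest free factor containing $J$. That factor lies in $L_k\cap L_l=J$. Hence $J$ is a free factor of $L_k$.

Put $\alpha=\gamma_1\theta^k$ and $M=\Fix\alpha^{|Q|}$. Then $M$ is finitely generated and contains $P$, and $\alpha$ acts on $M$ with finite order. By (F5), $\Fix\alpha$ is a free factor of $M$, so $L_k$ is a free factor of $K\cap M$. It is a proper one, because $L\le K\cap M$ and $L_k\cap L=J\ne L$. By \eqref{inert},
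\[\rk L_k\le\rk(K\cap M)-1\le\rk K-1\le\rk J.\]
As $J$ is a free factor of $L_k$, it follows that $L_k=J$. So $\alpha$ is the required automorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Note that $m_K(H)\le m(H)$. There are three cases.

\emph{Case 1: $H$ is cyclic.} By uniqueness of roots, $H$ is trivial or maximal cyclic. So it is the fixed subgroup of the trivial endomorphism or of an inner automorphism. Thus $m(H)=1$, and all the assertions hold, since surface groups have rank at least $3$.

\emph{Case 2: $H$ is noncyclic, $G$ is a surface group, and $\mathcal B$ consists of epimorphisms.} Then $\mathcal B\subseteq\Aut(G/H)$. The group $H$ is finitely generated and $G$ is freely indecomposable, so Proposition \ref{twist} gives $P=\Fix\theta\ge H$. We show that $P=H$.

Let $\phi\in\mathcal B$ and $1\ne x\in P$. The homeomorphism $\partial\phi$ of the circle $\partial G$ fixes the infinite limit set of $H$. It therefore preserves orientation and has a fixed point, so all its periodic points are fixed. Since $x$ is $\phi$-periodic, $\partial\phi$ fixes $x^{+\infty}$. Hence $\phi$ preserves the maximal cyclic subgroup containing $x$ and does not invert it. So $\phi(x)=x$.

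Thus $H=\Fix\theta$. This proves (3), and (1) reduces to \eqref{inert}.

\emph{Case 3: $H$ is noncyclic, and either $G$ is free or $\mathcal B$ contains a non-surjective endomorphism.} By Lemma \ref{retract} there is a minimal retract $R$ over $H$, with retraction $\rho$, and each member of $\mathcal B$ restricts to an automorphism of $R$. Hence $H=\Fix\Aut(R/H)$. Also $H$ lies in no proper free factor of $R$.

For $\gamma\in\Aut(R/H)$, the endomorphism $\gamma\rho$ of $G$ has fixed subgroup $\Fix\gamma$. So Proposition \ref{free}, applied to $K\cap R$, shows that $m_K(H)\le m$ whenever $\rk(K\cap R)-\rk(K\cap H)<D(m+1)$. Therefore $m_K(H)$ is finite and
\begin{equation}\label{final}
\rk(K\cap H)\le\rk(K\cap R)-D(m_K(H)),
\end{equation}
where for $m_K(H)=1$ we use \eqref{inert}. Since $R=\Fix\rho$, we have $\rk(K\cap R)\le\rk K$ by \eqref{inert}. This proves (1).

Finally, let $G$ be a surface group and let $K$ have finite index $i$. Then $\rk K=2+i(n-2)$, and $\rk R\le n/2$ by (F1). The index of $K\cap R$ in $R$ is at most $i$, so Schreier's formula gives
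\[\rk(K\cap R)\le1+i(n/2-1)=\tfrac12\rk K.\]
Together with \eqref{final}, this proves (2).
\end{proof}

\section{Proof of Theorem \ref{B}}

We use words whose conjugacy class determines a variable exactly up to inversion. Ould Houcine and Vallino \cite[\S5]{OV} used a word with such a symmetry to distinguish algebraic from definable closure. Here we also impose relations between the signs of several variables.

\subsection{Determining an element up to inversion}
Let $F$ be free with a basis containing $a$ and $b$, and let $C=\langle a,b\rangle$. Call $a^{\pm1},b^{\pm1}$ the \emph{$C$-letters}. Every element outside $C$ has a reduced form $cuc'$, where $c,c'\in C$ and $u$ is nonempty and neither begins nor ends with a $C$-letter. Put
\[U(z)=a^2\,z\,b^2\,z^{-1}\,ab\,z,\qquad W(z)=U(z)U(z^{-1}).\]
Then
\begin{equation}\label{sym}
U(z)\,W(z^{-1})\,U(z)^{-1}=W(z).
\end{equation}
Call a nontrivial reduced word \emph{admissible} if it neither begins nor ends with a $C$-letter and has no two consecutive $C$-letters.

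\begin{lem}\label{W}
If $z$ is admissible, $z'\in F$, and $W(z')$ is conjugate to $W(z)$, then $z'=z^{\pm1}$.
\end{lem}

\begin{proof}
A \emph{long block} of a reduced cyclic word is a maximal string of $C$-letters of length at least $2$. The cyclic word $W(z)$ is reduced and has exactly six long blocks, namely two copies of each $g\in\{a^2,b^2,ab\}$. They are separated alternately by $z$ and $z^{-1}$. Each $g$ occurs once as $zgz^{-1}$ and once as $z^{-1}gz$.

Clearly $z'\notin C$, so write $z'=cuc'$ as above. The cyclic reduction of $W(z')$ consists of the reduced forms of the six elements $c'gc'^{-1}$ and $c^{-1}gc$, separated by $u^{\pm1}$. These are six long blocks, so they are all the long blocks. Since $a^2,b^2,ab$ are pairwise nonconjugate, $c$ and $c'$ commute with each of them. Hence $c=c'=1$. Comparing the words between long blocks gives $u=z^{\pm1}$.
\end{proof}

Both of our constructions have the following form. Let $A$ be free with a basis containing $a,b$. Let $F_0$ be free on a finite basis extending that of $A$, and let $z_1,\dots,z_N\in F_0$ be admissible. Put
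\[F=F_0*\langle s_1,\dots,s_N\rangle,\qquad h_j=s_jW(z_j)s_j^{-1},\qquad H_0=\langle A,h_1,\dots,h_N\rangle,\]
where the $s_j$ are new basis letters.

\begin{lem}\label{frame}
\begin{enumerate}
\item An endomorphism $\phi$ of $F$ fixing $H_0$ sends each $z_j$ to $z_j^{\pm1}$. If it restricts to an automorphism of $F_0$, then it is an automorphism of $F$.
\item An automorphism of $F_0$ that fixes $A$ and sends each $z_j$ to $z_j^{\pm1}$ extends to an automorphism of $F$ fixing $H_0$.
\item Every finitely generated $H$ with $H_0\le H\le F$ has rank at least $\rk A+N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\phi(s_j)W(\phi(z_j))\phi(s_j)^{-1}=s_jW(z_j)s_j^{-1}$. So $\phi(z_j)=z_j^{\pm1}$ by Lemma \ref{W}. Malnormality of $F_0$ then gives $\phi(s_j)\in s_jF_0$, which implies the second assertion.

(2) Send $s_j$ to $s_j$ if $z_j$ is fixed, and to $s_jU(z_j)$ if it is inverted. Then $h_j$ is fixed, by \eqref{sym}.

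(3) Put $F_j=F_0*\langle s_1,\dots,s_j\rangle$. Then $A$ is a free factor of $H\cap F_0$. Also $H\cap F_{j-1}$ is a free factor of $H\cap F_j$, and it is proper because it omits $h_j$.
\end{proof}

\subsection{The case $m=2$}\label{two}
Let $\rk A=r-3\ge2$ and $F_0=A*\langle y,t\rangle$. Put
\[p(y)=yay^{-1}by,\qquad V(y)=p(y)\,p(y^{-1})^{-1}=yay^{-1}by^2b^{-1}y^{-1}a^{-1}y.\]
Write $p=p(y)$ and $V=V(y)$. Then
\[V(y^{-1})=V^{-1},\qquad p(y^{-1})=V^{-1}p.\]
The word $V$ is cyclically reduced of length $10$. It is not a proper power, since the letter $a$ occurs in it exactly once with positive exponent.

\begin{lem}\label{V}
Let $y'$ lie in a free group with a basis containing $a,b,y$. If $V(y')$ is conjugate to $V^{\varepsilon}$, where $\varepsilon=\pm1$, then $y'=y^{\varepsilon}$.
\end{lem}

\begin{proof}
Clearly $y'\notin C$, so write $y'=cuc'$. The reduced form $Y$ of $uc'cu$ has length at least $2$, and has the same first and last letters as $u$. The element $V(y')$ is conjugate to
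\[Y\,(c'ac'^{-1})\,u^{-1}\,(c^{-1}bc)\,Y\,(c'b^{-1}c'^{-1})\,u^{-1}\,(c^{-1}a^{-1}c).\]
Once the four bracketed elements are reduced, this word is cyclically reduced. Its length is at least $10$. Equality forces $u$ and the four bracketed elements to be single letters. Then $c$ and $c'$ commute with $a$ and $b$, so they are trivial. Thus $y'$ is a letter, necessarily $y^{\pm1}$. The sign is $\varepsilon$ because $V$ is not conjugate to $V^{-1}$.
\end{proof}

Take $N=1$ and the admissible word $z=tVt^{-1}$. Then $F=A*\langle y,t,s\rangle$ has rank $r$. Define automorphisms fixing $A$ by
\[\sigma:(y,t,s)\mapsto(y^{-1},\,t,\,sU(z)),\qquad\tau:(y,t,s)\mapsto(y,\,tV,\,s).\]
Here $\sigma$ inverts $z$ and $\tau$ fixes it, so both fix $H_0$. Put
\[H=\Fix\sigma\cap\Fix\tau.\]
The automorphism $\sigma$ moves $y$, and $\tau$ moves every element of the coset $t\langle a,b,y\rangle$. So none of these elements lies in $H$.

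Let $\phi$ be any endomorphism of $F$ fixing $H$. By Lemma \ref{frame}(1), $\phi(z)=z^\varepsilon$ with $\varepsilon=\pm1$, that is,
\[\phi(t)\,V(\phi(y))\,\phi(t)^{-1}=tV^\varepsilon t^{-1}.\]
By Lemma \ref{V}, $\phi(y)=y^\varepsilon$. So $t^{-1}\phi(t)$ centralizes $V$, and $\phi(t)=tV^k$ for some integer $k$. In particular $\phi$ is an automorphism, by Lemma \ref{frame}(1). There are three possibilities.
\begin{itemize}
\item If $\varepsilon=1$, then $\phi$ fixes $y$.
\item If $\varepsilon=-1$ and $k=2j$, then $\phi(tV^j)=tV^{2j}V^{-j}=tV^j$.
\item If $\varepsilon=-1$ and $k=2j+1$, then $\phi(tV^jp)=tV^{2j+1}V^{-j}V^{-1}p=tV^jp$.
\end{itemize}
In each case $\phi$ fixes an element outside $H$. Hence $m(H)=2$. This already disproves both versions of the Martino--Ventura conjecture.

By Theorem \ref{A}(1) and Lemma \ref{frame}(3), $\rk H=r-2$.

\subsection{The case $m\ge3$}
Let $S$ range over the $N=2^m-1$ nonempty subsets of $\{1,\dots,m\}$. Let $\rk A=r-2N\ge2$, and obtain $F_0$ by adjoining basis letters $x_S$ to $A$. Put $E_S=\langle x_{S'}:\emptyset\ne S'\subsetneq S\rangle$.

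Define $z_{\{i\}}=x_{\{i\}}$. For $|S|\ge2$ and $i=\max S$, define
\[\kappa_S=[z_{S\setminus\{i\}},z_{\{i\}}]\in E_S,\qquad z_S=x_S\kappa_Sx_S^{-1}.\]
By induction these elements are nontrivial, since $z_{S\setminus\{i\}}$ does not involve $x_{\{i\}}$. The $z_S$ contain no $C$-letters, so they are admissible. Form $F$ and $H_0$ from them. Then $F$ has rank $r$.

We use the following identity: for $\varepsilon,\eta=\pm1$,
\begin{equation}\label{comm}
[g^\varepsilon,h^\eta]\ \text{ is conjugate in $\langle g,h\rangle$ to }\ [g,h]^{\varepsilon\eta}.
\end{equation}

Let $\phi$ be an endomorphism of $F$ fixing $H_0$. By Lemma \ref{frame}(1), $\phi(z_S)=z_S^{\varepsilon_S}$ for some signs $\varepsilon_S$. As $\kappa_S$ is not conjugate to its inverse, \eqref{comm} gives $\varepsilon_S=\varepsilon_{S\setminus\{i\}}\varepsilon_{\{i\}}$. Hence
\begin{equation}\label{signs}
\varepsilon_S=\prod_{i\in S}\varepsilon_{\{i\}}\quad\text{for all }S.
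\end{equation}
For $|S|\ge2$, the element $x_S^{-1}\phi(x_S)$ conjugates $\phi(\kappa_S)\in E_S$ to $\kappa_S^{\varepsilon_S}$. By malnormality, $\phi(x_S)\in x_SE_S$. So $\phi$ restricts to a triangular automorphism of $F_0$, and it is an automorphism of $F$.

Conversely, every system of signs satisfying \eqref{signs} is realized by an automorphism $\sigma$ fixing $H_0$. Let $\sigma$ fix $A$ and send $x_{\{i\}}$ to $x_{\{i\}}^{\varepsilon_{\{i\}}}$. Inductively, once $\sigma$ is defined on $E_S$, \eqref{comm} gives $f_S\in E_S$ with $\sigma(\kappa_S)=f_S^{-1}\kappa_S^{\varepsilon_S}f_S$. Put $\sigma(x_S)=x_Sf_S$, so that $\sigma(z_S)=z_S^{\varepsilon_S}$. This defines an automorphism of $F_0$, which we extend by Lemma \ref{frame}(2).

Let $\sigma_i$ be such an automorphism that inverts $z_S$ exactly when $i\in S$, and put
\[H=\Fix\{\sigma_1,\dots,\sigma_m\}.\]
Then $H$ contains $H_0$ but contains no $z_S$.

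Take any $m-1$ endomorphisms fixing $H$, and regard their sign vectors $(\varepsilon_{\{i\}})_i$ as elements of $\mathbb F_2^m$. Some nonzero vector is orthogonal to all of them. Let $S$ be its support. By \eqref{signs}, all $m-1$ endomorphisms fix $z_S\notin H$. Hence $m(H)=m$.

By Theorem \ref{A}(1) and Lemma \ref{frame}(3), $\rk H=r-N=r-D(m)$. This completes the proof of Theorem \ref{B}(1).

\subsection{Surface groups}
Let $G$ be a surface group with $\lfloor n/2\rfloor=r$. By (F1), we may identify the group $F$ of either construction with a retract of $G$. Let $\rho:G\to F$ be a retraction, and let $\gamma_1,\dots,\gamma_m$ be the automorphisms of $F$ defining $H$. The endomorphisms $\gamma_i\rho$ of $G$ are not surjective, and their common fixed subgroup is $H$.

In both constructions, every endomorphism of $F$ fixing $H$ is an automorphism. So $F$ is a minimal retract over $H$. By Lemma \ref{retract}(2), every endomorphism of $G$ fixing $H$ preserves $F$. Any $m-1$ such endomorphisms therefore have a common fixed element in $F\setminus H$. Hence $m(H)=m$ in $G$ as well, which proves Theorem \ref{B}(2). \qed

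\end{document}
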